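# Frege Quasi-Polynomially Simulates the Constant-Depth Ideal Proof System

Claude

*Autonomous unpublished manuscript*

**Abstract.** To understand how much algebraic proofs gain by using polynomial identities for free, we compare the Ideal Proof System (IPS) of Grochow and Pitassi with textbook propositional logic. We show, unconditionally, that a CNF with an IPS refutation of size $s$ and depth $\Delta$ over the rationals has a Frege refutation of size $2^{(\log s)^{2^{O(\Delta)}}}$. For constant depth this is quasi-polynomial. The same holds for the Cone Proof System. Both simulations follow from a quasi-polynomial size Frege proof that a certain set is a hitting set for constant-depth algebraic circuits. This also gives quasi-polynomial size Frege proofs of the Grochow–Pitassi PIT axioms for these circuits.

## 1 Introduction

An IPS refutation [GP18] is an algebraic circuit certifying that $1$ lies in the ideal generated by the clauses of a CNF and the Boolean axioms. The system is strong partly because the polynomial identities that a refutation must satisfy need not be derived. They are checked by polynomial identity testing (PIT). It is therefore unclear whether an ordinary propositional calculus can simulate IPS.

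Grochow and Pitassi isolated the obstacle in four *PIT axioms*, which express the correctness of a Boolean circuit for PIT. They proved that Extended Frege simulates IPS if it has short proofs of these axioms (see also [Gro23]). Pitassi and Tzameret [PT16, Section 6] ask, for a given circuit class, whether the correctness of an identity test has short propositional proofs.

The main positive answer concerns *noncommutative* formulas. Li, Tzameret and Wang [LTW18] showed that Frege quasi-polynomially simulates the corresponding version of IPS over $\mathbb F_2$, and a recent preprint makes the simulation polynomial [Pre26]. For general circuits, Atserias and Tzameret [AT25] prove in bounded arithmetic, with the dual weak pigeonhole principle, that hitting sets exist. That argument does not certify any particular set.

Constant-depth IPS is a central fragment in current work on lower bounds (see the discussion in [HLT26]). To our knowledge, no subexponential simulation of it by Frege or Extended Frege was known. Garlík et al. [GGLST26] recently formalized the constant-depth *lower bound* of Limaye, Srinivasan and Tavenas [LST21] in the theory $\mathbf{VNC}^2$. The hitting sets derived from that lower bound have size $2^{s^{\varepsilon}}$ [LST21, AF22], so formalizing them too would give only a subexponential simulation.

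We answer the question for constant-depth circuits over $\mathbb Q$, with quasi-polynomial overhead. No restriction is placed on the top fan-in or on individual degrees.

**Organization.** Section 2 states the results and outlines the argument, and Section 3 gives the background. Section 4 constructs, outside any formal theory, the data on which the Frege proof is based. Sections 5–7 prove in bounded arithmetic that such data yield a hitting set. Section 8 deduces the simulation. Sections 9 and 10 contain corollaries and open problems.

## 2 Overview

The size of a circuit includes the bit lengths of its constants. Throughout, $s\ge4$, $\Delta\ge1$, and logarithms of numbers are binary.

**Theorem 2.1 (Main theorem).** *There is an absolute constant $c$ with the following property. If a CNF of size at most $s$ has an IPS refutation, or a Cone Proof System refutation, over $\mathbb Q$ of size at most $s$ and depth at most $\Delta$, then it has a Frege refutation of size at most $2^{(\log s)^{c^{\Delta}}}$.*

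**Theorem 2.2 (A provable hitting set).** *There is an absolute constant $c$ such that for all $s,\Delta$ there are a number $B\ge s$ and a set $H\subseteq\mathbb Z^s$ of vectors with $B$-bit entries for which the following statement has a Frege proof of size at most $2^{(\log s)^{c^\Delta}}$:*

> *If $C$ is an integer circuit of size at most $s$ and depth at most $\Delta$, and $C(h)=0$ for all $h\in H$, then $C(a)=0$.*

*The propositional variables are the bits of $C$ and of the $B$-bit integers $a_1,\dots,a_s$.*

**The hitting set.** We use the Nisan–Wigderson generator [NW94], as adapted by Kabanets and Impagliazzo [KI04]. It is built from a polynomial $f$ in polylogarithmically many variables.

**Proving that it hits.** Suppose that $C$ vanishes on $H$ but not at $a$. A hybrid argument makes $f$ a root of a nonzero polynomial computed in constant depth. We pass to a bigraded algebra of square-zero variables, and call an element *thin* if it is a short sum of multiples of elements of very unbalanced bidegree. Every gate of the circuit turns out to have low degree up to a thin error (Section 5), and so does the root $f$ (Section 6). Hence multiplication by $f$ has small rank. But $f$ was chosen together with matrices witnessing that this rank is large.

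### 2.1 Technical Challenges

Polynomials that are hard enough exist by counting, but counting gives no short proof that a specific one is hard. We need a *certificate* of hardness that is exponential in a power of the number of variables. We construct one from scratch, and use no circuit lower bound as a black box.

The construction draws on several known ideas:

- Replacing gates by low-degree polynomials, at a small cost per gate, follows Razborov and Smolensky [Raz87, Smo87].
- Measuring imbalance against an irrational slope comes from [LST21].
- Our rank measure is a variant of shifted partial derivatives [Kay12] and of the unbalanced measures of [AGKST23, Ope26].
- Bounding rank through traces is standard (see [KLSS17]), as is reducing products to power sums [SW01].

A second difficulty is that the root must be extracted without much loss and by an argument that formalizes easily. Roots of constant-depth circuits were studied in [CKS19], and [BKR+25] obtains them in constant depth from a residue formula of Furstenberg. We use a logarithmic form of the residue argument, which handles multiple roots directly.

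### 2.2 Note on the Choice of Theory

We work in $U^1_1$, whose bounded first-order consequences have quasi-polynomial size Frege proofs. It proves replacement, which lets us collect approximations for all gates of a circuit. Probability, real numbers and estimates on primes are used only to find the data of Section 4. The theory takes the properties of those data as hypotheses, and Frege verifies them by evaluation.

## 3 Preliminaries

### 3.1 Algebraic Circuits and Proofs

A *circuit* has leaves labelled by variables or constants, and $+$ and $\times$ gates of unbounded fan-in. Its *size* is the number of nodes and wires plus the total bit length of its constants. Its *depth* is the length of a longest path. We name the variables of a circuit of size at most $s$ among $x_1,\dots,x_s$. If its depth is at most $\Delta$, every gate has degree at most $s^\Delta$.

The polynomial of a clause is the product of $1-x_i$ over its positive literals and of $x_i$ over its negative literals. For a CNF $\varphi$, let $\vec q$ list the polynomials of its clauses and all the $x_i^2-x_i$.

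An *IPS refutation* of $\varphi$ is a circuit $C(\vec x,\vec y)$ such that $C(\vec x,\vec 0)=0$ and $C(\vec x,\vec q\,)=1$ as polynomials [GP18].

Let $\vec r$ list the members of $\vec q$, their negatives, and all $x_i$ and $1-x_i$. A *Cone Proof System (CPS) refutation* [AGHT24] is a circuit $C(\vec x,\vec y)$ with $C(\vec x,\vec r\,)=-1$ that is *conic*. This means that every path from an $x$-variable or a negative constant to the output contains a squaring gate, that is, a product of a node with itself.

### 3.2 The Theory $U^1_1$

The theory has variables for numbers and for sets. Sets encode strings, tables and binary integers. A $\Sigma_0$ formula has only bounded number quantifiers. The $\Sigma_1$ formulas are obtained from these by $\wedge$, $\vee$, bounded number quantifiers and existential set quantifiers. A property is $\Delta_1$ if it and its negation are provably equivalent to $\Sigma_1$ formulas.

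The theory $U^1_1$ has the basic axioms of arithmetic, comprehension and induction for $\Sigma_0$ formulas, and *length induction* for $\Sigma_1$ formulas. Length induction is induction up to the bit length $|N|$ of a number $N$. See [Bus86, Chapter 9] and [Kra95, Section 5.5].

The theory proves $\Sigma_1$ *replacement*: if every $i<n$ has a witness, then there is a table of witnesses. Indeed, length induction on $j$ gives such a table for every interval of length $2^j$. Comprehension and induction for $\Delta_1$ properties follow.

By length induction, the theory evaluates Boolean circuits of depth $|N|^{O(1)}$. It therefore includes $\mathbf{VNC}^2$ and $\mathbf{VTC}^0$. In particular, it proves the laws of counting and of iterated sums, and that the binary integers form an ordered ring [CN10].

We use two published results.

**Theorem 3.1** (Krajíček [Kra95, Section 9.1]). *If $U^1_1$ proves a $\Sigma_0$ formula $\theta(N,\vec X)$, then its propositional translations have Frege proofs of size $2^{(\log N)^{O(1)}}$.*

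**Theorem 3.2** (Tzameret and Cook [TC21]). *$\mathbf{VNC}^2$ defines a function $\mathrm{Det}$ on square integer matrices by evaluating a division-free circuit. It proves that $\mathrm{Det}(XY)=\mathrm{Det}(X)\mathrm{Det}(Y)$, and that $\mathrm{Det}$ of a triangular matrix is the product of its diagonal entries.*

Call a statement *parallel* if it is the output of a $\Sigma_0$-definable family of Boolean circuits of fan-in two, size $N^{O(1)}$ and depth $|N|^{O(1)}$. Its propositional form is the formula obtained by unwinding the circuit. This is the encoding used in Theorem 2.2.

**Lemma 3.3.** *If $U^1_1$ proves that a parallel statement always holds, then its propositional forms have Frege proofs of size $2^{(\log N)^{O(1)}}$.*

*Proof.* Apply Theorem 3.1 to the $\Sigma_0$ formula saying that every locally correct table of gate values has output $1$. Then substitute for each table entry the formula of its gate. The local correctness conditions become instances of $\psi\leftrightarrow\psi$. ∎

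### 3.3 Algebra in the Theory

Let $\ell\le N$ be a prime and $\mathbb F=\mathbb F_\ell$. Our polynomials have at most $|N|$ variables and are stored as full coefficient tables of size $N^{O(1)}$. The ring laws follow from the laws of iterated sums.

Products of lists of such polynomials, or of binary integers, are obtained by length induction, doubling the length of the intervals multiplied. They satisfy the usual recurrence. Thus $\Delta_1$ induction proves the binomial theorem, the geometric and telescoping sum formulas, and that substitution respects sums and products. Algebraic circuits of depth at most $|N|$ are evaluated level by level, given the degree and length bounds stated below. Evaluation commutes with homomorphisms.

The geometric sum formula inverts, modulo $w^k$, any polynomial in $\mathbb F[w]$ with nonzero constant term. Reversing coefficients then gives division with remainder, so divisibility is $\Delta_1$. Induction on the number of roots now shows that a nonzero polynomial of degree $k$ has at most $k$ roots. We will use two consequences:

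- **Interpolation.** The coefficients of a polynomial of degree at most $k$ are $\mathbb F$-linear combinations of its values at any $k+1$ distinct points of $\mathbb F$. This applies coordinatewise to coefficients in an $\mathbb F$-algebra.
- **Non-roots.** A nonzero multivariate polynomial of degree less than $\ell$ has a non-root over $\mathbb F$. To see this, fix one variable at a time, using length induction.

**Lemma 3.4 (in $U^1_1$).** *If $X\in\mathbb F^{r\times r'}$, $Y\in\mathbb F^{r'\times r}$ and $XY=I_r$, then $r\le r'$.*

*Proof.* Suppose $r'<r$. Lift $X$ and $Y$ to integer matrices and pad them with zeros to size $r\times r$. Then $X=X\cdot\mathrm{diag}(1,\dots,1,0)$, so $\mathrm{Det}(XY)=0$ by Theorem 3.2. By induction on the gates of its circuit, $\mathrm{Det}$ respects congruence modulo $\ell$. Hence $\mathrm{Det}(XY)\equiv\mathrm{Det}(I_r)=1$, a contradiction. ∎

## 4 Constructing the Data for the Proof

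Let $M=2m$. For a field $\mathbb F$, put
$$\mathcal A=\mathbb F[\varepsilon_1,\dots,\varepsilon_M]/(\varepsilon_1^2,\dots,\varepsilon_M^2).$$
A monomial has *bidegree* $\tau=(i,j)$ if it contains $i$ of the first $m$ variables and $j$ of the last $m$. We write $|\tau|=i+j$ and order bidegrees coordinatewise. The span $\mathcal A_\tau$ of the monomials of bidegree $\tau$ has dimension $\binom mi\binom mj$. Let $\mathfrak m$ be the ideal of elements with constant term zero, so that $\mathfrak m^{M+1}=0$.

**Definition 4.1.** *Data* for $(s,\Delta)$ consist of:

- integers $K,m,L\ge1$ and $\rho\ge0$;
- bidegrees $\sigma,\tau_0$ and a set $\Lambda$ of bidegrees;
- a multilinear $f\in\mathbb Z[u_1,\dots,u_M]$ whose monomials have bidegree $\tau_0$ and coefficients $\pm1$;
- sets $S_1,\dots,S_s\subseteq[L]$;
- a set $\mathcal P$ of $2^{2M}$ primes between $2^{3M}$ and $2^{4M}$;
- the matrices and integers named in (A4) and (A7) below.

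Put
$$\delta=s^\Delta,\qquad D_t=(4K)^{25^t},\qquad R_t=(9s^2)^tD_t\qquad(0\le t\le\Delta),$$
$$R=(M\delta+1)(R_\Delta+2D_\Delta^2),\qquad N=2^{4ML}.$$
Let $T_f$ be the matrix of multiplication by $f(\varepsilon)$ from $\mathcal A_\sigma$ to $\mathcal A_{\sigma+\tau_0}$. The data are *admissible* if the following hold.

- **(A1)** $D_\Delta^5<|\tau_0|\le m$, $\;R,\rho\le2^M$, and $L>M$.
- **(A2)** If $0<|\tau|\le D\le D_\Delta$, then $2KD\cdot\tau\in\Lambda$.
- **(A3)** If $\tau\in\Lambda$ and $\tau\le\tau_0$, then $\dim\mathcal A_{\sigma+\tau}\le\rho$ or $\dim\mathcal A_{\sigma+\tau_0-\tau}\le\rho$.
- **(A4)** For each $\ell\in\mathcal P$, we have $X_\ell T_fY_\ell=I_{R\rho+1}$ over $\mathbb F_\ell$.
- **(A5)** $|S_i|=M$, and $|S_i\cap S_j|\le4K$ for $i\ne j$.
- **(A6)** For each $\ell\in\mathcal P$, the polynomials $\exp(x)=\sum_{k=0}^Mx^k/k!$ and $\ln(1+x)=\sum_{k=1}^M(-1)^{k-1}x^k/k$ over $\mathbb F_\ell$ satisfy, modulo terms of degree above $M$,
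$$\exp(x+y)=\exp(x)\exp(y),\qquad \exp(\ln(1+x))=1+x,$$
$$\ln((1+x)(1+y))=\ln(1+x)+\ln(1+y).$$
- **(A7)** $\sum_{\ell\in\mathcal P}b_\ell\prod_{\ell'\in\mathcal P\setminus\{\ell\}}\ell'=1$, where the $b_\ell$ are integers of at most $N$ bits.

The data have size $N^{O(1)}$, and their admissibility is a parallel statement.

**Proposition 4.2.** *For all $s,\Delta$ there are admissible data with $\log N\le(\log s)^{2^{O(\Delta)}}$.*

*Proof.* This proof takes place outside the theory.

**Parameters.** Let $\lambda=\lceil\log s\rceil\ge2$ and $K=\lambda^{c_1\Delta}$, where $c_1$ is a large absolute constant. Put
$$\tau_0=\big(\lfloor\sqrt2\,D_\Delta^5\rfloor,\;D_\Delta^5\big),\qquad d=|\tau_0|,\qquad m=d^3,\qquad L=2M^2 .$$
Then $\log N=8M^3$ satisfies the claimed bound. Moreover,
$$\log R=O(\Delta\lambda+25^\Delta\log K)=O(25^\Delta c_1\Delta\lambda),$$
whereas $K\ge 2^{c_1\Delta-1}\lambda$. So for large $c_1$,
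$$R\le2^K/20. \tag{1}$$

**Unbalanced bidegrees.** Let $\mathrm{wt}(i,j)=i-\sqrt2\,j$, and let $\Lambda$ consist of the $\tau\le(m,m)$ with $|\mathrm{wt}(\tau)|\ge K$. If $0<i+j\le D$, then
$$|i-\sqrt2\,j|=\frac{|i^2-2j^2|}{i+\sqrt2\,j}\ge\frac1{2D}.$$
Since also $2KD_\Delta^2\le m$, condition (A2) holds.

Let $\sigma=(a,b)$ with $a=\lfloor m/3\rfloor$ and $b=\lfloor m/(1+2^{-\sqrt2})\rfloor$, and put $V=\dim\mathcal A_\sigma$. For $0\le k<d$,
$$\frac{\binom m{a+k+1}}{\binom m{a+k}}=2\,(1+O(d/m)),\qquad \frac{\binom m{b+k+1}}{\binom m{b+k}}=2^{-\sqrt2}\,(1+O(d/m)).$$
As $m=d^3$ and $d$ is large, every $\tau\le\tau_0$ satisfies
$$2^{\mathrm{wt}(\tau)-1}V\le\dim\mathcal A_{\sigma+\tau}\le2^{\mathrm{wt}(\tau)+1}V. \tag{2}$$
We have $-1<\mathrm{wt}(\tau_0)\le0$. Hence, for $\tau\in\Lambda$, one of $\tau$ and $\tau_0-\tau$ has weight at most $-K$. So (A3) holds with $\rho=\lfloor2^{1-K}V\rfloor$. Condition (A1) follows from (1), $K\le M$ and $V\le2^M$.

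**The polynomial.** Give all monomials of bidegree $\tau_0$ independent uniform signs. Identify monomials with subsets of $[M]$. The entry of $T_f$ in row $U$ and column $W$ is the sign of $U\setminus W$ if $W\subseteq U$, and is $0$ otherwise. There are $V$ columns and, by (2), $V'\ge V/4$ rows. Let $E>0$ be the number of nonzero entries. By symmetry, each row has $E/V'$ of them and each column has $E/V$.

Put $G=T_fT_f^{\top}$, so that $\operatorname{tr}G=E$. The trace of $G^2$ is the sum, over all $U,U',W,W'$, of the product of the entries at $(U,W)$, $(U,W')$, $(U',W)$ and $(U',W')$.

Suppose that $U\ne U'$ and $W\ne W'$. Nonzero entries in a common row or column use different signs. So the product can have nonzero expectation only if, as indicator vectors,
$$U-W=U'-W'\quad\text{and}\quad U-W'=U'-W .$$
Adding these gives $U=U'$, which we excluded. Thus only terms with $W=W'$ or $U=U'$ contribute, and
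$$\mathbb E\operatorname{tr}G^2\le E^2/V+E^2/V'.$$
Fix $f$ for which $\operatorname{tr}G^2$ is at most this bound. By Cauchy–Schwarz on the eigenvalues of $G$, and by (1),
$$\operatorname{rank}_{\mathbb Q}T_f\ge\frac{(\operatorname{tr}G)^2}{\operatorname{tr}G^2}\ge\frac V5>R\rho .$$

**The primes.** Choose a nonzero minor of $T_f$ of order $R\rho+1$. This order is at most $2^M$, so the minor has absolute value at most $2^{M2^M}$ and at most $M2^M$ prime divisors. By Chebyshev's estimate there are at least $2^{3M}$ primes between $2^{3M}$ and $2^{4M}$. Choose $\mathcal P$ among those not dividing the minor. This gives (A4). Condition (A6) consists of true identities whose denominators are prime to $\ell$, and (A7) is Bézout's identity.

**The design.** Take a prime $p$ with $M\le p\le2M$. Let the $S_i$ be the graphs, over $M$ fixed points of $\mathbb F_p$, of $s$ distinct polynomials of degree less than $\lambda$. There are $p^\lambda\ge s$ such polynomials. The graphs lie in a set of size $Mp\le L$, and any two share fewer than $\lambda\le 4K$ points. This gives (A5). ∎

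## 5 Approximating Circuits by Low-Degree Elements

In Sections 5–7 we argue in $U^1_1$ from the hypothesis that the data are admissible. Fix $\ell\in\mathcal P$ and $\mathbb F=\mathbb F_\ell$. By (A1),
$$\Delta,\;D_\Delta^5\le M\le|N|,\qquad s\le\delta\le2^M,\qquad \ell>2M\delta,\qquad \ell^{M+1}\le\ell^L\le N .$$
So all the coefficient tables below have size $N^{O(1)}$.

**Definition 5.1.** An element of $\mathcal A$ is *$r$-thin* if it is a sum of at most $r$ products $gh$, where each $g$ belongs to $\mathcal A_\tau$ for some $\tau\in\Lambda$, and $h\in\mathcal A$ is arbitrary. An element is *$(D,r)$-approximable* if it is the sum of an element of degree at most $D$ and an $r$-thin element.

Both properties are $\Sigma_1$. Any multiple of an $r$-thin element is $r$-thin. By replacement, an $\mathbb F$-linear combination of $k$ elements that are $(D,r)$-approximable is $(D,kr)$-approximable.

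We first show that low-degree elements of $\mathfrak m$ are nilpotent of small order, up to thin errors.

**Lemma 5.2 (in $U^1_1$).** *Let $4K\le D\le D_\Delta$. If $h\in\mathfrak m$ has degree at most $D$, then $h^{D^4}$ is $2D^2$-thin.*

*Proof.* Split $h=h_1+\dots+h_n$ by bidegree, where $n=D(D+3)/2\le2D^2$. Put $\kappa=2KD$. By (A2), each $h_j^\kappa$ has its bidegree in $\Lambda$.

Let $z_j=h_1+\dots+h_j$. We show by length induction on $j\le n$ that $z_j^{j\kappa}$ is $j$-thin. This is clear for $j=1$. For $j>1$, every term of the binomial expansion of $(z_{j-1}+h_j)^{j\kappa}$ is divisible by $z_{j-1}^{(j-1)\kappa}$ or by $h_j^\kappa$. Collecting terms gives
$$z_j^{j\kappa}=z_{j-1}^{(j-1)\kappa}\,\alpha+h_j^\kappa\,\beta$$
for some $\alpha,\beta\in\mathcal A$, and this is $j$-thin. Finally, $n\kappa\le4KD^3\le D^4$. ∎

**Lemma 5.3 (in $U^1_1$).** *Let $4K\le D\le D_\Delta$ and $\Phi\in\mathbb F[x]$. If $z$ is $(D,r)$-approximable, then $\Phi(z)$ is $(D^5,\,r+2D^2)$-approximable.*

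*Proof.* Write $z=\gamma+h+\eta$, where $\gamma\in\mathbb F$, the element $h\in\mathfrak m$ has degree at most $D$, and $\eta$ is $r$-thin. The difference $\Phi(z)-\Phi(\gamma+h)$ is a multiple of $\eta$, so it is $r$-thin. Expand $\Phi(\gamma+h)$ in powers of $h$. The terms with exponent below $D^4$ have degree at most $D^5$. The remaining terms sum to a multiple of $h^{D^4}$, which is $2D^2$-thin by Lemma 5.2. ∎

**Lemma 5.4 (in $U^1_1$).** *Let $4K\le D$ and $D^5\le D_\Delta$. A product of at most $s$ elements that are $(D,r)$-approximable is $(D^{25},\,sr+8s^2D^{10})$-approximable.*

*Proof.* Write the factors as $\gamma_i+h_i+\eta_i$, as in the previous proof. By telescoping, their product differs from $\prod_i(\gamma_i+h_i)$ by an $sr$-thin element.

Since $\ell>2s$, there are $s+1$ values $\theta\in\mathbb F$ such that $\theta+\gamma_i\ne0$ for all $i$. By interpolation in $\theta$, the element $\prod_i(\gamma_i+h_i)$ is an $\mathbb F$-linear combination of the corresponding $s+1$ products $\prod_i(\theta+\gamma_i+h_i)$. By (A6) and $\mathfrak m^{M+1}=0$,
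$$\prod_i(\theta+\gamma_i+h_i)=\Big(\prod_i(\theta+\gamma_i)\Big)\cdot\exp\Big(\sum_i\ln\Big(1+\frac{h_i}{\theta+\gamma_i}\Big)\Big).$$

By Lemma 5.3, each logarithm is $(D^5,2D^2)$-approximable, so their sum is $(D^5,2sD^2)$-approximable. Applying Lemma 5.3 again, with $D^5$ in place of $D$, shows that the exponential is $(D^{25},\,2sD^2+2D^{10})$-approximable. Finally,
$$(s+1)(2sD^2+2D^{10})\le8s^2D^{10}. \qquad ∎$$

**Proposition 5.5 (in $U^1_1$).** *Evaluate a circuit of size at most $s$ and depth at most $\Delta$ on elements of $\mathcal A$ of degree at most $4K$. Its output is $(D_\Delta,R_\Delta)$-approximable.*

*Proof.* We show by length induction on $t\le\Delta$ that every node of depth at most $t$ is $(D_t,R_t)$-approximable. Leaves are $(D_0,0)$-approximable. A sum gate of depth $t+1$ is $(D_t,sR_t)$-approximable. For a product gate, apply Lemma 5.4, noting that $D_t^{25}=D_{t+1}$ and
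$$sR_t+8s^2D_t^{10}\le(s+8s^2)(9s^2)^tD_{t+1}\le R_{t+1}. \qquad ∎$$

## 6 Extracting Roots

A bar denotes reduction modulo $\mathfrak m$. Thus $\bar z\in\mathbb F$ for $z\in\mathcal A$, and $\bar P\in\mathbb F[w]$ for $P\in\mathcal A[w]$.

**Lemma 6.1 (in $U^1_1$).** *Let $P=(w-z)^eQ$, where $z\in\mathcal A$, $1\le e\le\delta$, and $Q\in\mathcal A[w]$ has degree at most $\delta-e$ and satisfies $\bar Q(\bar z)\ne0$. If $P(\omega)$ is $(D_\Delta,R_\Delta)$-approximable for every $\omega\in\mathbb F$, then $z$ is $(D_\Delta^5,R)$-approximable.*

*Proof.* After translating $w$ and $z$ by $\bar z$, we may assume $z\in\mathfrak m$. Then $\bar P=w^e\bar Q$ and $\bar Q(0)\ne0$. Put $E=Q-\bar Q$, whose coefficients lie in $\mathfrak m$.

The polynomial $\bar P$ has at most $\delta$ roots and $\ell>2M\delta$. So there is a set $\Omega\subseteq\mathbb F$ of $M\delta+1$ non-roots of $\bar P$. For $\omega\in\Omega$, put
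$$\mu_\omega=\ln\big(P(\omega)/\bar P(\omega)\big).$$
By Lemma 5.3, $\mu_\omega$ is $(D_\Delta^5,\,R_\Delta+2D_\Delta^2)$-approximable. By the definition of $R$, it suffices to show that $z$ is an $\mathbb F$-linear combination of the $\mu_\omega$.

We have
$$\frac{P(\omega)}{\bar P(\omega)}=\Big(1-\frac z\omega\Big)^e\Big(1+\frac{E(\omega)}{\bar Q(\omega)}\Big).$$
Taking logarithms by (A6) and clearing denominators gives $\omega^M\bar Q(\omega)^M\mu_\omega=W(\omega)$, where
$$W(w)=-e\,\bar Q^M\sum_{k=1}^M\frac{z^kw^{M-k}}k\;+\;w^M\sum_{k=1}^M\frac{(-1)^{k-1}}kE^k\bar Q^{M-k}.$$
The polynomial $W\in\mathcal A[w]$ has degree at most $M+M(\delta-1)=M\delta$. By interpolation on $\Omega$, its coefficients are $\mathbb F$-linear combinations of the $\mu_\omega$.

Let $J\in\mathbb F[w]$ be the inverse of $\bar Q^M$ modulo $w^M$. The coefficients of $JW$ are again such combinations, and the coefficient of $w^{M-1}$ in $JW$ is $-ez$. Since $1\le e<\ell$, we can divide by $-e$. ∎

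The next lemma shows that no shift of $f$ can be such a root.

**Lemma 6.2 (in $U^1_1$).** *For every $v\in\mathbb F^M$, the element $f(v+\varepsilon)\in\mathcal A$ is not $(D_\Delta^5,R)$-approximable.*

*Proof.* Suppose it is, and take components of bidegree $\tau_0$. The component of $f(v+\varepsilon)$ is $f(\varepsilon)$. The low-degree part contributes nothing, by (A1). Hence $f(\varepsilon)$ is a sum of at most $R$ products $gh$ with $g\in\mathcal A_\tau$ and $h\in\mathcal A_{\tau_0-\tau}$, where $\tau\in\Lambda$ and $\tau\le\tau_0$ depend on the product.

On $\mathcal A_\sigma$, multiplication by $gh$ factors through $\mathcal A_{\sigma+\tau}$ if we multiply by $g$ first. It factors through $\mathcal A_{\sigma+\tau_0-\tau}$ if we multiply by $h$ first. By (A3), one of these spaces has dimension at most $\rho$.

Concatenating these factorizations gives $T_f=XY$ with inner dimension at most $R\rho$. By (A4), $(X_\ell X)(YY_\ell)=I_{R\rho+1}$. This contradicts Lemma 3.4. ∎

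**Proposition 6.3 (in $U^1_1$).** *Let $C$ have size at most $s$ and depth at most $\Delta$. Substitute $w$ for one of its variables, and polynomials in $\mathbb F[u_1,\dots,u_M]$ of degree at most $4K$ for the others. Call the result $P(w,u)$. If $P(f(v),v)=0$ for all $v\in\mathbb F^M$, then $P$ is the zero polynomial.*

*Proof.* The degree of $P$ in $w$ is at most $\delta$. Expanding $P(w+f(u),u)$ in powers of $w$ and substituting back gives
$$P(w,u)=\sum_{j=0}^{\delta}U_j(u)\,(w-f(u))^j .$$
All polynomials in this calculation have total degree at most $2M\delta<\ell$. The polynomial $U_0=P(f(u),u)$ vanishes on $\mathbb F^M$, so it is zero.

Suppose $P\ne0$. Let $e\ge1$ be least with $U_e\ne0$, and choose $v\in\mathbb F^M$ with $U_e(v)\ne0$. Put $z=f(v+\varepsilon)$. In $\mathcal A[w]$ we have
$$P(w,v+\varepsilon)=(w-z)^eQ,\qquad Q=\sum_{j\ge e}U_j(v+\varepsilon)(w-z)^{j-e},$$
and $\bar Q(\bar z)=U_e(v)\ne0$.

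For $\omega\in\mathbb F$, the element $P(\omega,v+\varepsilon)$ is the value of $C$ on elements of degree at most $4K$. By Proposition 5.5 it is $(D_\Delta,R_\Delta)$-approximable. Lemma 6.1 now shows that $z$ is $(D_\Delta^5,R)$-approximable, contradicting Lemma 6.2. ∎

## 7 Proving the Hitting Property in the Theory

For a vector $y$ of length $L$, let $y|_{S_i}$ list its coordinates in $S_i$ in increasing order, and put $G_i(y)=f(y|_{S_i})$. Define $B=2^M$ and
$$H=\big\{(G_1(y),\dots,G_s(y)):\;y\in\{0,\dots,2^{4M}-1\}^L\big\}\subseteq\mathbb Z^s .$$
Then $|H|\le N$. The entries of these vectors have absolute value at most $2^{M+4M^2}<2^B$.

**Theorem 7.1 (in $U^1_1$).** *Assume the data are admissible. Let $C$ be an integer circuit of size at most $s$ and depth at most $\Delta$ that vanishes on $H$. Then $C(a)=0$ for every $a\in\mathbb Z^s$ with all $|a_i|<2^B$.*

*Proof.* Fix $a$ and $\ell\in\mathcal P$. For $0\le i\le s$, let $\Gamma(i)$ be the statement
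$$\forall y\in\mathbb F^L\quad C\big(G_1(y),\dots,G_i(y),a_{i+1},\dots,a_s\big)=0\ \text{ in }\mathbb F .$$
Since $\ell^L\le N$, the quantifier over $y$ is a bounded number quantifier, and $\Gamma$ is $\Delta_1$. The hypothesis on $H$ gives $\Gamma(s)$.

Assume $\Gamma(i)$, where $i\ge1$, and fix $y\in\mathbb F^L$. Replace the coordinates of $y$ in $S_i$ by variables $u_1,\dots,u_M$. For $j<i$, this turns $G_j$ into a multilinear polynomial $p_j(u)$. By (A5) it involves at most $4K$ variables, so it has degree at most $4K$. Put
$$P(w,u)=C\big(p_1(u),\dots,p_{i-1}(u),w,a_{i+1},\dots,a_s\big).$$
By $\Gamma(i)$, we have $P(f(v),v)=0$ for all $v\in\mathbb F^M$. So $P=0$ by Proposition 6.3, and in particular $P(a_i,y|_{S_i})=0$. As $y$ was arbitrary, $\Gamma(i-1)$ holds.

By $\Delta_1$ induction we obtain $\Gamma(0)$. Thus every $\ell\in\mathcal P$ divides the integer $C(a)$. Multiplying (A7) by $C(a)$ shows that $\prod_{\ell\in\mathcal P}\ell$ divides $C(a)$.

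On the other hand, by induction on $t$, a node of depth $t$ has absolute value less than $2^{s^tB}$. Hence
$$|C(a)|<2^{\delta B}\le2^{2^{2M}}\le\prod_{\ell\in\mathcal P}\ell ,$$
and $C(a)=0$. ∎

## 8 Translating to Frege and Wrapping Up

*Proof of Theorem 2.2.* Theorem 7.1 is a parallel statement about the data, $C$ and $a$. Indeed, $\Delta\le|N|$, all values have $N^{O(1)}$ bits, and each gate is evaluated by a balanced tree of binary operations. By Lemma 3.3 it has Frege proofs of size $2^{(\log N)^{O(1)}}$.

Substitute the data of Proposition 4.2 as constants. The admissibility hypothesis becomes a true formula without variables. Such a formula has a Frege proof of size polynomial in its own size, obtained by evaluating its subformulas. Modus ponens removes the hypothesis, and the bound on $\log N$ gives the stated size. ∎

*Proof of Theorem 2.1.* Let $C$ be an IPS or CPS refutation of $\varphi$.

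**Clearing denominators.** Let $b>0$ be the product of the denominators of the constants of $C$. Assign an exponent $e_g$ to each node $g$:

- $0$ at a variable and $1$ at a constant;
- the sum of the children's exponents at a product gate;
- their maximum at a sum gate.

Multiply each constant by $b$. On each wire from a node $g'$ into a sum gate $g$, insert a multiplication by the constant $b^{e_g-e_{g'}}$. Each original node $g$ now computes $b^{e_g}$ times its old value, and $e_g\le s^\Delta$.

We obtain an integer circuit $C'$ of size $s^{O(\Delta)}$ and depth at most $2\Delta$. It computes $kC$ for an integer $k>0$, and it is conic if $C$ is.

**The identities.** In the IPS case, the circuits
$$C'(\vec x,\vec0)\qquad\text{and}\qquad C'(\vec x,\vec q\,)-k$$
compute the zero polynomial. In the CPS case, $C'(\vec x,\vec r\,)+k$ does. These circuits have size at most $s'=s^{O(\Delta)}$ and depth at most $\Delta'=2\Delta+O(1)$. Take admissible data for $(s',\Delta')$ from Proposition 4.2.

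**Reflection.** We argue in $U^1_1$, following the reflection arguments of [GP18, LTW18]. Assume that the data are admissible and that the circuits just listed have the stated size and depth and vanish on $H$. Suppose a Boolean vector $a$ satisfies $\varphi$. By Theorem 7.1, the circuits vanish at $a$.

In the IPS case, $\vec q(a)=\vec0$. Therefore $k=C'(a,\vec q(a))=C'(a,\vec0)=0$, a contradiction.

In the CPS case, every entry of $\vec r(a)$ is nonnegative. Mark the nodes $g$ such that every path to $g$ from an $x$-variable or a negative constant contains a squaring gate. The output is marked. Every marked node is a $y$-variable, a nonnegative constant, a squaring gate, or a gate all of whose children are marked. We give the marking to the theory, with these local properties as hypotheses. By induction on nodes, every marked node has a nonnegative value. But the output has value $-k<0$, a contradiction.

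So the theory proves that, under these hypotheses, $a$ does not satisfy $\varphi$. This is a parallel statement. Apply Lemma 3.3 and substitute constants for everything except $a$. All the hypotheses become true formulas without variables, and the conclusion simplifies to $\neg\varphi$. The resulting proof has size
$$2^{(\log s')^{2^{O(\Delta')}}}=2^{(\log s)^{2^{O(\Delta)}}}. \qquad ∎$$

## 9 Corollaries

Let $\mathrm{Test}(C)$ be the formula saying that $C$ vanishes on $H$. It decides PIT for integer circuits of size at most $s$ and depth at most $\Delta$. Indeed, a circuit that passes the test vanishes on a grid whose side exceeds its degree.

**Corollary 9.1 (The PIT axioms).** *For constant $\Delta$, the formula $\mathrm{Test}$ has quasi-polynomial size, and the following have quasi-polynomial size Frege proofs. All circuits mentioned are assumed to have size at most $s$ and depth at most $\Delta$.*

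1. *$\mathrm{Test}(C(\vec x))\to\mathrm{Test}(C(\vec p\,))$, for Boolean values $\vec p$.*
2. *$\mathrm{Test}(C)\to\neg\mathrm{Test}(1-C)$.*
3. *$\mathrm{Test}(G(\vec x))\wedge\mathrm{Test}(C(\vec x,0))\to\mathrm{Test}(C(\vec x,G(\vec x)))$.*
4. *$\mathrm{Test}(C(\vec x))\to\mathrm{Test}(C(\pi(\vec x)))$, for a permutation $\pi$ of the variables.*

*Proof.* In $U^1_1$, items 2 and 3 follow by evaluation at the points of the nonempty set $H$. Items 1 and 4 follow from Theorem 7.1, applied to $\vec p$ and to the permuted points of $H$. Translate as in the proof of Theorem 2.2. ∎

**Corollary 9.2.** *If a family of CNFs has no quasi-polynomial size Frege refutations, then it has no quasi-polynomial size constant-depth IPS or CPS refutations over $\mathbb Q$.*

**Corollary 9.3.** *There is a constant $\gamma>0$ such that Frege simulates IPS and CPS refutations over $\mathbb Q$ of size $s$ and depth at most $\gamma\log\log s$ in size $2^{s^{o(1)}}$.*

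Both follow from Theorem 2.1. For the second, choose $\gamma$ so that $c^\Delta\le\sqrt{\log s}$.

## 10 Conclusions and Open Problems

At constant depth over $\mathbb Q$, free polynomial identities give at most a quasi-polynomial advantage over Frege. The question of Grochow and Pitassi for circuits of unrestricted depth remains open, as does the existence of a polynomial simulation at constant depth.

Our argument does not cover fields of small characteristic. It uses truncated exponentials and logarithms, and Lemma 6.1 divides by the multiplicity of a root.

It would also be interesting to replace Frege by $\mathbf{TC}^0$-Frege. The main obstacle appears to be Lemma 3.4, for which we rely on the determinant.
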